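\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theoremA}{Theorem A}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\C{\mathbb C}
\def\HH{\mathbb H}
\def\Hel{\mathcal H}
\def\F{\mathcal F}
\def\K{\mathcal K}
\def\PP{\mathcal P}
\def\vf{\varphi}
\def\ve{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\Tw}{Tw}
\DeclareMathOperator{\Fl}{Flux}

\begin{document}

\title[Helicity of H\"older flows]{On the helicity of H\"older continuous flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
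The helicity of exact volume-preserving flows without rest points on a closed three-manifold is extended to flows that are merely H\"older continuous, with any exponent $\alpha>\frac12$. The extension is real-valued, invariant under topological conjugacy, and continuous under uniform convergence with bounded H\"older norms. The threshold $\frac12$ is shown to be sharp: if $\alpha<\frac12$, then the helicity of smooth flows takes every real value in each $C^\alpha$ neighborhood of the Hopf flow. The proofs rest on plane topology and on volume estimates for neighborhoods of orbits.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed connected three-manifold, oriented by a volume form $\vol$. A smooth volume-preserving flow $\vf$ on $M$, with generator $X$, is called exact if $\iota_X\vol=dA$ for some $1$-form $A$. Its helicity is the number
\begin{equation}\label{hel}
\Hel(\vf)=\int_M A\wedge dA .
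\end{equation}

Arnold \cite{Ar} identified \eqref{hel} with the average asymptotic linking number of pairs of orbits; see also \cite{Vo}. This led him to ask whether helicity is invariant under conjugation by homeomorphisms that preserve volume and orientation, and whether it can be defined for flows that are only continuous. Both questions reappear in \cite[Chapter III, Problem 4.8]{AK} and \cite{Gh}. Results for suspensions and for flows preserving a regular contact form are due to Gambaudo and Ghys \cite{GG} and to M\"uller and Spaeth \cite{MS}, respectively. A generalized helicity for certain weak solutions of the Euler equations is studied in \cite{GKN}.

Edtmair and Seyfaddini \cite{ES} proved the topological invariance for flows without rest points. They also extended helicity to continuous flows without rest points whose orbits have measure zero. Their extension builds on \cite{CHMSS}, and takes values in the abelianization of the group of compactly supported area-preserving homeomorphisms of the disc. A real number is extracted from it through a non-canonical projection, supplied by the axiom of choice. Moreover, no real-valued extension can be continuous under uniform convergence, since \eqref{hel} itself is not \cite{GG,MS}. This leaves open the problem of how much regularity a flow needs in order to have a real helicity which depends on it continuously.

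We solve this problem in the H\"older scale, apart from the borderline exponent. Theorems \ref{thm:def} and \ref{thm:main} provide a formula for the helicity of exact flows of class $C^\alpha$ without rest points, whenever $\alpha>\frac12$. The resulting number is invariant under topological conjugacy, and
\begin{equation}\label{cont}
\Hel(\vf_k)\to\Hel(\vf)\qquad\text{if $\vf_k\to\vf$ uniformly, with bounded $C^\alpha$ norms.}
\end{equation}
To our knowledge, property \eqref{cont} is new even if all the flows involved are smooth. Theorem \ref{thm:sharp} shows that it fails for every $\alpha<\frac12$. The exponent $\alpha=\frac12$, and flows with rest points, are not covered by our results.

Direct analytic estimates stop at the exponent $\frac23$. Indeed, two typical orbit segments of a $C^\alpha$ flow may have about $R^{3-2/\alpha}$ encounters at distance $R$, and each of them may contribute to the Gauss linking integral. Below $\frac23$ one has to exploit cancellations.

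We write helicity as the mean linking number of a short orbit segment, closed by its chord, with the neighboring orbits. We do not estimate this linking number itself, but show that it becomes integrable after the addition of a coboundary. The coboundary is read off in a cross-section punctured at two orbits. It is a twisting number in an annular covering, of the kind used in \cite{MM}. A theorem of Hopf on closed curves \cite{Ho} reduces its increments to a count of the times at which an orbit almost repeats itself. If there are many such times, then the orbit has a neighborhood of small volume, and few other orbits can follow it. These two effects balance, and the scale $R$ contributes at most $R^{2-1/\alpha}$, up to a logarithm.

Section \ref{sec:curves} contains the facts about plane curves that we need, and Section \ref{sec:flows} describes the local structure of H\"older flows. The main results are stated in Section \ref{sec:main} and proved in Section \ref{sec:proofs}.

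\section{Plane curves}\label{sec:curves}

\subsection{Loops in a cylinder}
Let $P$ and $Q$ be paths in $\C/\Z$, with lifts $\widetilde P$ and $\widetilde Q$ to $\C$. We set
\[
n(P,Q)=\#\{j\in\Z:\ \widetilde P\cap(\widetilde Q+j)\neq\emptyset\}.
\]
By $b(P,Q)$ we denote the largest absolute value of the degree of a loop that consists of at most two subpaths of $P$ or $Q$, run in either direction. The same notation applies to paths in $\C$, through their projections.

The first lemma goes back to Hopf \cite{Ho}.

\begin{lemma}\label{lem:hopf}
A loop of degree $m\geq2$ in $\C/\Z$ has a subloop of degree $j$ for every integer $j\in(0,m)$.
\end{lemma}

\begin{proof}
Parametrize a lift $\ell$ in such a way that $\ell(t+1)=\ell(t)+m$ and $\operatorname{Im}\ell$ is maximal at $0$. Consider the function $\ell(t)-\ell(s)-j$ on the triangle $0\leq s\leq t\leq1$. It equals $-j$ on the diagonal. Along the side $s=0$ it goes from $-j$ to $m-j$ in the closed lower half-plane, and along the side $t=1$ it comes back in the closed upper half-plane. Hence it has a zero.
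\end{proof}

\begin{lemma}\label{lem:cyl}
{\rm (i)} One has that $n(P,P)\leq 2b(P,P)+1$ and
\[
b(P,Q)\leq 1+6\max\{n(P,P),n(Q,Q),n(P,Q)\}.
\]
{\rm (ii)} Assume that a loop in $\C/\Z$ is a concatenation of paths $P_1,\dots,P_L$ with $b(P_i,P_j)\leq k$ for all $i,j$, where $k$ is an integer. Then its degree is at most $(k+1)L$ in absolute value.
\\ {\rm (iii)} Assume that a path with real endpoints $\xi,\xi'$ lies otherwise in the upper half-plane $\HH$, and admits a decomposition as in {\rm (ii)}. Then $|\xi-\xi'|\leq c(k+1)L$ for an absolute constant $c$.
\end{lemma}

\begin{proof}
(i) The first inequality is clear. Let a loop of degree $m\geq2$ consist of two subpaths, with consecutive lifts $A$ and $B$. By Lemma \ref{lem:hopf}, for each integer $j\in(0,m)$ either $A+j$ meets one of $A$, $B$, $A+m$, or $B+j$ meets one of $B$, $A+m$, $B+m$. The second inequality follows.

(ii) We argue by induction on $L$, the case $L\leq2$ being trivial. Suppose that the degree exceeds $k+1$, and remove a subloop of degree $k+1$. This subloop does not consist of one or two subpaths of the $P_i$. It therefore contains at least two of the $L$ subdivision points in its interior, and the remaining loop consists of at most $L-1$ subpaths. Negative degrees are handled by reversing the loop.

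(iii) Join $\xi'$ to a nearest point of $\xi+\Z$ by a semicircle $Q$ in the lower half-plane. Then $n(Q,Q)=1$ and $n(P_i,Q)\leq4$. Apply (i) and (ii).
\end{proof}

\subsection{Paths in a twice punctured plane}\label{sub:tw}
Let $\Pi$ be an oriented topological plane, and let $e$ be a simple arc in $\Pi$ with endpoints $x$ and $z$. The winding number of a loop $c$ about $z$ is denoted by $\lk(c,z)$.

Let $\Gamma$ be the group generated by $\zeta\mapsto\zeta+1$ and $\zeta\mapsto\zeta/(4\zeta+1)$. The surface $\HH/\Gamma$ is a sphere with three cusps, represented by $0$, $\frac12$ and $\infty$. We identify it with $\Pi\setminus\{x,z\}$ in such a way that the cusps $0$ and $\frac12$ correspond to $x$ and $z$, and the geodesic between them corresponds to $e$. The orientation can be chosen so that
\begin{equation}\label{both}
\text{a loop of degree $j$ in $\HH/\Z$ winds $j$ times about both $x$ and $z$.}
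\end{equation}
Let $\mathcal W$ be the region above the semicircles that join consecutive points of $\frac12\Z$. Then $\mathcal W/\Z$ is mapped homeomorphically onto $\Pi\setminus e$.

Fix a point $o\notin e$ and a lift of it in $\mathcal W$. Let $\sigma$ be a path from $o$ to $x$ which misses $z$ and meets $x$ only at its end. Its lift converges to a real number $\xi(\sigma)$. If $\tau$ is a path of this kind which meets $e$ only at its end, then $\xi(\tau)\in\Z$. Given any path $\nu$ from $o$ to $x$ in $\Pi\setminus\{z\}$, we define
\[
\Tw(\nu,\sigma)=\lk(\nu\tau^{-1},z)+\xi(\tau)-\xi(\sigma).
\]
By \eqref{both}, this number depends neither on $\tau$ nor on the lift of $o$.

Only homotopy classes are involved in this definition. Indeed, normalize $\xi(\tau)=0$. The loop around $e$, and the loop around $x$ along $\tau$, are free generators of $\pi_1(\Pi\setminus\{x,z\},o)$ and correspond to the generators of $\Gamma$. If $\sigma$ is homotopic to $g\tau$, where $g$ is a word in these generators, then $\xi(\sigma)=g(0)$. Thus $\Tw(\nu,\sigma)$ is independent of the identification with $\HH/\Gamma$, and is unchanged if $\Pi$ is replaced by a smaller plane containing all the curves. It is also unchanged if $e$ varies within an open disc that does not contain $o$, since any two arcs from $x$ to $z$ in a disc are isotopic there.

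Finally, let $o',\nu',\sigma'$ be a second set of data, and let $\beta$ join $o$ to $o'$ in $\Pi\setminus e$. If the lifts of $o$ and $o'$ are the ends of a lift of $\beta$, then \eqref{both} yields
\begin{equation}\label{twdiff}
\Tw(\nu,\sigma)-\Tw(\nu',\sigma')=\lk(\nu\,\nu'^{-1}\beta^{-1},z)-\xi(\sigma)+\xi(\sigma').
\end{equation}

\section{H\"older flows}\label{sec:flows}

Fix a Riemannian metric on $M$, with distance $d$ and balls $B(x,r)$. The shortest geodesic between nearby points is denoted by $[x,y]$, and $dx$ stands for integration with respect to $\vol$.

A \emph{flow} is a continuous volume-preserving action $\vf=(\vf^t)$ of $\R$ on $M$. It is of class $C^\alpha$ if the map $(t,x)\mapsto\vf^tx$ is H\"older continuous with exponent $\alpha$ on $[-1,1]\times M$. Norms and convergence of flows refer to this map, with $M$ embedded in a Euclidean space. A flow is \emph{exact} if its asymptotic cycle \cite{Sc} vanishes, namely if
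\begin{equation}\label{exact}
\int_M\Big(\int_{\vf^{[0,t]}x}\omega\Big)dx=0\qquad\text{for every closed $1$-form $\omega$ and every $t>0$.}
\end{equation}
By Poincar\'e duality, this is the usual notion for smooth flows. It holds automatically if $M=S^3$. We denote by $\F^\alpha$ the set of exact flows of class $C^\alpha$ without rest points.

Throughout this section $\alpha\in(\frac12,1]$, and $\vf$ ranges in a family $\K\subset\F^\alpha$ that is bounded in $C^\alpha$ and compact under uniform convergence. Constants, including those in the relation $\lesssim$, are uniform over $\K$ and over the points of $M$. We write $r\ll r'$ if $r$ is chosen sufficiently small in terms of $r'$.

\subsection{Cross-sections}\label{sub:sections}
The flows in $\K$ do not have arbitrarily short periodic orbits, since otherwise one of them would have a rest point. Fix $T\in(0,\frac1{10})$ such that all periods exceed $10T$, and each set $\vf^{[-5T,5T]}x$ lies well inside a convex coordinate ball. By compactness,
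\begin{equation}\label{sep}
\text{if $|t|\leq10T$ and $d(\vf^tx,x)\to0$, then $t\to0$, uniformly.}
\end{equation}
Hence there exists a small $r_0>0$ such that
\begin{equation}\label{sync}
d(x,y)\leq r_0,\quad |s|,|t|\leq5T,\quad d(\vf^sx,\vf^ty)\leq r_0\quad\text{imply}\quad|s-t|<T/10 .
\end{equation}
We call $\gamma_x=\vf^{[-4T,4T]}x$ the \emph{plaque} of $x$. Near $x$, it is unchanged if $x$ is moved slightly along its orbit. It can be covered by $\lesssim R^{-1/\alpha}$ balls of radius $R$, for $R\leq1$.

Let $r_1\ll r_0$. If $\vf^{-t}y\in B(x,r_1)$ for some $|t|<\frac92T$, set
\[
\theta(x,y)=\frac{\int_{-5T}^{5T}t\,(r_1-d(x,\vf^{-t}y))_+\,dt}{\int_{-5T}^{5T}(r_1-d(x,\vf^{-t}y))_+\,dt}.
\]
This function is continuous in $(\vf,x,y)$, and \eqref{sync} shows that $\theta(x,\vf^ty)=\theta(x,y)+t$ for small $t$. Thus
\[
\Sigma_x=\{z:\theta(x,z)=\theta(x,x)\}
\]
is a local cross-section through $x$. That is, $(z,t)\mapsto\vf^tz$ maps $\Sigma_x\times(-4T,4T)$ homeomorphically onto an open set. In these coordinates $\vol=\mu\times dt$ for a finite measure $\mu$ on $\Sigma_x$. If $\pi$ denotes the projection onto $\Sigma_x$, then $\Sigma_x=\pi(B(x,r_1))$. The following result is due to Whitney \cite{Wh}; see also \cite{CO}.

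\begin{theoremA}
A local cross-section of a continuous flow on a three-manifold is a topological surface.
\end{theoremA}

The connected surface $\Sigma_x$ is oriented by $M$ and the flow. It is not compact. Otherwise it would be a closed surface crossed exactly once by $\gamma_x$, and lying in a ball that misses the ends of $\gamma_x$.

For every $\ve>0$ there exists $\delta>0$ with the following properties, for $p,q\in B(x,r_1/2)$.
\begin{itemize}
\item[(P1)] If some plaque $\gamma_z$, $z\in\Sigma_x$, meets both $B(p,\delta)$ and $B(q,\delta)$, then every such plaque that meets $B(q,\delta)$ meets $B(p,\ve)$.
\item[(P2)] Every loop in $\pi(B(p,\delta))$ is, up to parametrization, the projection of a loop in $B(p,\ve)$.
\end{itemize}
Property (P1) is a consequence of equicontinuity. For (P2), lift short subpaths of the loop to $B(p,\delta)$ and join consecutive lifts by orbit segments, which are short by \eqref{sep}.

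Let $r_2\ll r_1$. By (P2), all loops in $\pi(B(x,r))$ are contractible in $\Sigma_x$ if $r\leq r_2$. Adding to $\pi(B(x,r))$ the discs bounded by its Jordan curves therefore produces a topological plane $\Pi_x(r)$. We set $\Pi_x=\Pi_x(r_2)$.

If $c$ is a loop in $B(x,r_2)$ which misses $\gamma_z$, let $\lk(c,z)$ be the intersection number of $\gamma_z$ with a disc spanning $c$ in this ball. For $z\in\Pi_x$, it agrees with the winding number of $\pi c$ about $z$. It vanishes if $c$ lies in a ball that misses $\gamma_z$. After decreasing $\delta$, we thus obtain a third property from (P1) and (P2), for $p,q\in B(x,r_2/2)$.
\begin{itemize}
\item[(P3)] A loop in $\pi(B(p,\delta))\cup\pi(B(q,\delta))$ which meets the first set has winding number zero about $z$, unless $\gamma_z$ meets $B(p,\ve)$. In particular, $\Pi_x(\delta)\subset\pi(B(x,\ve))$.
\end{itemize}

Fix $\eta_0\ll r_2$. Our constructions take place in $B(x,20\eta_0)$. If $d(x,x')\leq\eta_0$, then sliding along orbits identifies $\Pi_x(20\eta_0)$ with a subset of $\Pi_{x'}$, and preserves $\mu$ and the orientation. Identifications of this kind will be tacit.

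\subsection{Flux}
Fix a smooth triangulation of $M$ with mesh $\ll\eta_0$. A \emph{polygon} is a loop in some ball $B(x,20\eta_0)$ whose sides are geodesic segments or edges of the triangulation. For a side $I$, set
\[
W_I(z)=1+\int_{-4T}^{4T}\dist(\vf^tz,I)^{-1/\alpha}\,dt\qquad\text{for $z\in\Sigma_x$.}
\]

\begin{lemma}\label{lem:W}
The functions $W_I$ are uniformly bounded in $L^q(\mu)$ for each $q\in[1,2\alpha)$. If $c$ is a polygon with sides $I_1,\dots,I_n$, then $c$ misses $\gamma_z$ for a.e.\ $z$, and
\[
|\lk(c,z)|\leq C_n\sum_jW_{I_j}(z).
\]
\end{lemma}

\begin{proof}
The first assertion follows from Jensen's inequality, since $\dist(\cdot,I)^{-q/\alpha}$ is integrable over $M$ when $q/\alpha<2$. By H\"older continuity, $W_I(z)=\infty$ if $\gamma_z$ meets $I$.

Suppose that $\gamma_z$ misses $c$. Subdivide $[-4T,4T]$ by setting $t_{i+1}=t_i+(\ve d_i)^{1/\alpha}$, where $d_i=\dist(\vf^{t_i}z,c)$ and $\ve$ is a small constant. The number of intervals is $\lesssim\sum_jW_{I_j}(z)$. In coordinates, each corresponding piece of $\gamma_z$ can be deformed into its chord without crossing $c$. The Gauss integral of this chord with $c$ is
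\[
\lesssim d_i\int_c|y-\vf^{t_i}z|^{-2}\,|dy|\lesssim n .
\]
The sum of these integrals differs from $\pm\lk(c,z)$ only by the solid angles that a spanning disc subtends at the ends of $\gamma_z$. These are $\lesssim n$.
\end{proof}

\begin{lemma}\label{lem:avoid}
For every $\eta>0$ there exist $\delta>0$ and a finite set $Y\subset M$ with the following property. If $p,p'\in B(x,5\eta_0)$ are at distance at least $\eta$ from $\gamma_z$, then there is $q\in Y\cap B(x,2\eta_0)$ such that $[p,q]\cup[q,p']$ is at distance at least $\delta$ from $\gamma_z$.
\end{lemma}

\begin{proof}
Cover $\gamma_z$ by $\lesssim\delta^{-1/\alpha}$ balls of radius $\delta$ centered on it. The points $q\in B(x,\eta_0)$ for which $[p,q]$ or $[p',q]$ comes within $3\delta$ of a given center fill a volume $\lesssim\delta^2/\eta^2$. Since $2-\frac1\alpha>0$, some $q$ avoids all these sets if $\delta$ is small. Replace it by a nearby point of a fine net.
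\end{proof}

The \emph{flux} through a polygon $c$ is
\[
\Fl(c)=\int\lk(c,z)\,d\mu(z).
\]
It is additive in $c$. A \emph{primitive} of $\vf$ is a bounded Borel function $a$, defined near the diagonal of $M\times M$, such that
\[
a(x,y)+a(y,y')-a(x,y')=\Fl\big([x,y][y,y'][y',x]\big).
\]

\begin{lemma}\label{lem:prim}
Every $\vf\in\K$ has a primitive. The integrals $\int_Ma(x,\vf^hx)\,dx$ associated with two primitives agree for small $h>0$. The primitives can be chosen so that, for each small $h$, this integral is continuous in $\vf\in\K$.
\end{lemma}

\begin{proof}
Let $\Delta$ be a face of the triangulation. By Fubini's theorem, $T\Fl(\partial\Delta)$ is the integral over $y\in M$ of the intersection number of $\Delta$ with $\vf^{[0,T]}y$. This integral converges absolutely by the proof of Lemma \ref{lem:W}. The intersection number of a simplicial $2$-cycle with a path from $y$ to $y'$ has the form $\int\omega+g(y')-g(y)$, where $\omega$ is closed and $g$ is bounded. By \eqref{exact}, the cochain $\Delta\mapsto\Fl(\partial\Delta)$ thus vanishes on cycles. It is then the coboundary of a simplicial $1$-cochain $a_0$, which we choose to depend linearly on it.

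Let $v(x)$ be a vertex nearest to $x$, and fix a short edge path between any two nearby vertices. If $E$ is the path from $v(x)$ to $v(y)$, then
\[
a(x,y)=a_0(E)+\Fl\big([x,y][y,v(y)]E^{-1}[v(x),x]\big)
\]
defines a primitive, by the additivity of the flux.

The flux of a polygon is jointly continuous in $\vf$ and in the vertices. To see this, write it as $1/T$ times an integral over the points $\vf^tz\in M$, with $0<t<T$. The integrands converge a.e.\ by homotopy invariance, and are bounded in $L^q$ for some $q>1$. Since $v$ is locally constant off a null set, the continuity assertion follows by dominated convergence.

The difference of two primitives is additive on nearby triples. Its sum along a finely subdivided path is therefore invariant under homotopy. Hence this difference equals $\int_{[x,y]}\omega+g(y)-g(x)$ near the diagonal, with $\omega$ closed and $g$ bounded and Borel. By \eqref{exact}, it does not contribute to the integral.
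\end{proof}

\subsection{Renormalized integrals}\label{sub:ren}
Endow the set
\[
\PP=\{(x,z):x\in M,\ z\in\Sigma_x\}
\]
with the finite measure $dm=d\mu(z)\,dx$. Fix $h_0\ll\eta_0$, and let $0<h\leq h_0$. The map $F_h(x,z)=(\vf^hx,z)$ is a measure-preserving bijection between two subsets of $\PP$. Both contain all pairs with $\dist(x,\gamma_z)\leq r_2$.

A \emph{corrector} is a measurable function $D\colon\PP\to\R$ that vanishes where $\dist(x,\gamma_z)>\eta_0$. We set $\partial_hD=D\circ F_h-D$, where the first term is $0$ off the domain of $F_h$. If $w+\partial_hD\in L^1(m)$ for some corrector $D$, we define
\[
\int^*w\,dm=\int(w+\partial_hD)\,dm .
\]
This number does not depend on $D$. Indeed, the truncations $E^{(n)}$ of a corrector $E$ at the levels $\pm n$ satisfy
\begin{equation}\label{trunc}
\int\partial_hE^{(n)}\,dm=0\qquad\text{and}\qquad|\partial_hE^{(n)}|\leq\min\{|\partial_hE|,2n\}.
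\end{equation}
Hence $\partial_hE$ has integral zero whenever it is integrable. The same principle underlies the proof of the topological invariance of the Calabi invariant in \cite{GG}.

\section{Main results}\label{sec:main}

Close the orbit segment $\vf^{[0,h]}x$ by its chord, and set
\[
w_h(x,z)=\lk\big(\vf^{[0,h]}x\cdot[\vf^hx,x],\,z\big)\qquad\text{for a.e. $(x,z)\in\PP$.}
\]
Our first result defines helicity in terms of this function.

\begin{theorem}{\rm{\bf [Definition of helicity]}}\label{thm:def}
Let $\alpha\in(\frac12,1]$, let $\vf\in\F^\alpha$, and let $a$ be a primitive of $\vf$. Then $\int^*w_h\,dm$ exists for all small $h>0$, and the number
\begin{equation}\label{def}
\Hel(\vf)=\frac1h\bigg(\int_Ma(x,\vf^hx)\,dx+\int^*w_h\,dm\bigg)
\end{equation}
is independent of $h$, of $a$, and of the auxiliary constants of Section \ref{sec:flows}.
\end{theorem}

The next theorem collects the properties of this number.

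\begin{theorem}{\rm{\bf [Case $\alpha>\frac12$]}}\label{thm:main}
Let $\alpha\in(\frac12,1]$. The functional $\Hel\colon\F^\alpha\to\R$ given by \eqref{def} does not depend on the Riemannian metric, and has the following properties.
\\ {\rm (i)} It agrees with \eqref{hel} on smooth flows.
\\ {\rm (ii)} If $\vf_k,\vf\in\F^\alpha$, the sequence $\{\vf_k\}$ is bounded in $C^\alpha$, and $\vf_k\to\vf$ uniformly, then $\Hel(\vf_k)\to\Hel(\vf)$.
\\ {\rm (iii)} If $\vf,\psi\in\F^\alpha$ and $\psi^t=f\vf^tf^{-1}$ for a homeomorphism $f$ that preserves volume and orientation, then $\Hel(\psi)=\Hel(\vf)$.
\end{theorem}

\begin{remark}
No regularity is required of $f$ in (iii). For smooth $\vf$ and $\psi$, this assertion is the invariance theorem of \cite{ES}. Our proof does not use that theorem, and we do not compare \eqref{def} with the extension constructed there.
\end{remark}

Volume preservation, exactness and H\"older bounds pass to uniform limits. Theorem \ref{thm:main} thus has a consequence that involves the classical helicity only.

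\begin{corollary}\label{cor}
Let $\alpha>\frac12$, and let $\{\vf_k\}$ be a sequence of smooth exact flows that is bounded in $C^\alpha$. Assume that it converges uniformly to a flow without rest points. Then $\{\Hel(\vf_k)\}$ has a finite limit, which depends only on the limit flow.
\end{corollary}

Below the exponent $\frac12$ this conclusion fails, even if the limit flow is smooth and the convergence takes place in norm.

\begin{theorem}{\rm{\bf [Case $\alpha<\frac12$]}}\label{thm:sharp}
Let $\alpha\in(0,\frac12)$, and let $\vf$ be the Hopf flow on $S^3$. For every $c\in\R$ and $\delta>0$ there exists a smooth flow $\psi$ on $S^3$ without rest points such that
\[
\|\psi-\vf\|_{C^\alpha}<\delta\qquad\text{and}\qquad\Hel(\psi)=c.
\]
\end{theorem}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:def}}
We work with a family $\K$ as in Section \ref{sec:flows}, since uniform estimates will be needed for Theorem \ref{thm:main}. We begin by constructing the corrector.

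The $R$-neighborhood of a plaque has volume $\lesssim R^{3-1/\alpha}$. Hence, for some $\eta_1>0$, each ball $B(x,\eta_0)$ contains a point $o(x)$ at distance at least $\eta_1$ from $\gamma_x$. Let $p(x)$ be a point of $\gamma_x$ nearest to $o(x)$. We choose both points in a Borel way, and set
\[
\nu_x=[o(x),x],\qquad\sigma_x=[o(x),p(x)].
\]
Notice that
\begin{equation}\label{nontan}
\dist(y,\gamma_x)=d(y,p(x))\qquad\text{for $y\in\sigma_x$.}
\end{equation}
Let $\eta_2$ be the number $\delta$ that Lemma \ref{lem:avoid} associates with $\eta=\eta_1/2$. Let $\eta_3\ll\eta_2$; it may be taken arbitrarily small. Set
\[
\PP_0=\{(x,z)\in\PP:\dist(x,\gamma_z)<\eta_3\}.
\]
For a.e.\ $(x,z)\in\PP_0$, the segments $\nu_x$ and $\sigma_x$ miss $\gamma_z$. We define
\[
D(x,z)=\Tw(\pi\nu_x,\pi\sigma_x),
\]
computed in the plane $\Pi_x$ with an arc $e\subset\pi(B(x,\eta_3))$ from $x$ to $z$. Off $\PP_0$ we set $D=0$. By (P1) and (P3), the disc $\Pi_x(\eta_3)$ does not contain $\pi(o(x))$, so the choice of $e$ is immaterial. The function $D$ is measurable, because the homotopy classes that determine it are locally constant in $(x,z,o,p)$.

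Let $h\leq h_0$ and $x'=\vf^hx$. In the next three lemmas we assume that both $(x,z)$ and $(x',z)$ belong to $\PP_0$. Let $\beta$ be a broken geodesic from $o(x)$ to $o(x')$ at distance at least $\eta_2$ from $\gamma_x$, as provided by Lemma \ref{lem:avoid}. We discard the null set of those $z$ whose plaque meets one of the segments considered.

The sets $\pi(B(x,\eta_3))$ and $\pi(B(x',\eta_3))$ lie in a disc $\Pi_x(C\eta_3^\alpha)$, which misses $\pi\beta$ by (P1) and (P3). One arc $e$ therefore serves for both $x$ and $x'$. Since $w_h(x,z)=-\lk(\pi[x,x'],z)$, equation \eqref{twdiff} gives
\begin{equation}\label{identity}
(w_h+\partial_hD)(x,z)=\xi-\xi'-\lk\big(\nu_x[x,x']\nu_{x'}^{-1}\beta^{-1},z\big).
\end{equation}
Here $\xi$ and $\xi'$ are the real endpoints of a lift of $\pi\kappa$ to $\HH$, where
\[
\kappa=\sigma_x^{-1}\,\beta\,\sigma_{x'},
\]
and the lift is chosen so that its middle part lies in $\mathcal W$. For subpaths $P,Q$ of $\kappa$, the numbers $n(P,Q)$ and $b(P,Q)$ refer to the corresponding parts of this lift.

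Our task is to estimate $\xi-\xi'$. Set
\[
\rho=\rho(x,z)=\max_{|t|\leq T}\dist(\vf^tz,\gamma_x),\qquad V(R)=\vol\big\{y:\dist(y,\vf^{[-2T,2T]}x)\leq R\big\}.
\]
Then $\rho\lesssim\dist(x,\gamma_z)^\alpha$, so we may assume that $\rho\leq\eta_2/2$. For $R\leq2\eta_2$,
\begin{equation}\label{V}
R^3\lesssim V(R)\lesssim R,\qquad V(2R)\lesssim V(R),\qquad\mu\{z:\rho\leq R\}\lesssim V(R).
\end{equation}
The first two properties follow by covering with balls. The third follows from \eqref{sync} and the identity $\vol=\mu\times dt$.

\begin{lemma}\label{lem:small}
Let $q\in\kappa$ and $r\leq\eta_0$. Let $\ell$ be a loop that misses $\gamma_x\cup\gamma_z$, with $\lk(\ell,x)\neq0$ and $\lk(\ell,z)\neq0$. Assume that $\vf^t\ell\subset B(\vf^tq,r)$ for $|t|\leq3T$. Then
\[
\dist(q,\gamma_x)\leq r,\qquad\rho\leq2r,\qquad\max_{|u|\leq2T}\dist(\vf^ux,\vf^{[-3T,3T]}q)\leq r .
\]
\end{lemma}

\begin{proof}
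Let $\Delta_t$ be the geodesic cone over $\vf^t\ell$ with vertex $\vf^tq$, and let $y\in\{x,z\}$. By \eqref{sync}, the disc $\Delta_t$ can meet $\gamma_y$ only at times within $T/10$ of $t$, and its boundary misses $\gamma_y$. Its intersection number with $\gamma_y$ is therefore constant in $t$, and equals $\lk(\ell,y)\neq0$. In particular, every $\Delta_t$ meets $\gamma_x$.

Now let $|u|\leq2T$. The intersection number of $\Delta_t$ with $\vf^{[u,4T]}y$ equals $0$ for $t=-3T$ and $\lk(\ell,y)$ for $t=3T$. Hence $\vf^uy\in\Delta_t$ for some $t$. The three inequalities follow.
\end{proof}

We call a subpath of $\kappa$ an \emph{$R$-arc} if its length does not exceed $\ve R^{1/\alpha}$. Here $\ve$ is a small constant, which is fixed in the next proof. Set $k(R)=R/V(R)$, so that $k(R)\gtrsim1$.

\begin{lemma}\label{lem:count}
Let $\rho\leq R\leq\eta_2$, and let $P$ and $Q$ be $R$-arcs. Assume that either $R=\rho$ or $\dist(Q,\gamma_x)\geq R$. Then $n(P,Q)\lesssim k(R)$.
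\end{lemma}

\begin{proof}
The real endpoints account for at most one of the integers counted by $n(P,Q)$. Let $n$ be the number of the remaining ones. We may suppose that $n\geq2$. Each of them comes from points $p_i\in P$ and $q_i\in Q$, not on $\gamma_x$, such that $q_i=\vf^{t_i}p_i$ with $|t_i|<T/10$. Order them so that $t_1\leq\dots\leq t_n$. Fix $q\in Q$ and set
\[
s=\max\Big\{R,\ \max_{|u|\leq2T}\dist(\vf^ux,\vf^{[-3T,3T]}q)\Big\}.
\]
By the choice of $\eta_0$, we have that $2s\leq r_0$.

Let $i\neq j$ and $v=t_i-t_j$. Since $\vf^uq_i=\vf^{u+t_i}p_i$ and $\vf^{u+v}q_j=\vf^{u+t_i}p_j$, H\"older continuity yields
\begin{equation}\label{period}
d(\vf^uq,\vf^{u+v}q)\leq C\ve^\alpha R\leq R\qquad\text{for $|u|\leq4T$.}
\end{equation}

Let $\ell$ be the loop that runs from $q_i$ to $\vf^{t_i}p_j$ along $\vf^{t_i}P$, then to $q_j$ along the orbit, and back to $q_i$ along $Q$. Its projection lifts to a loop of nonzero degree in $\HH/\Z$. By \eqref{both}, it winds about both $x$ and $z$. Moreover, $\vf^t\ell\subset B(\vf^tq,r)$ for $|t|\leq3T$, where $r=C(\ve^\alpha R+|v|^\alpha)$. Lemma \ref{lem:small} and the assumption on $R$ imply that either $r>\eta_0$ or $r\geq s/2$. If $\ve$ is small enough, then in both cases
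\begin{equation}\label{apart}
|t_i-t_j|\gtrsim s^{1/\alpha}.
\end{equation}

Consider the numbers
\[
v_{i,l}=t_i-t_1+l(t_n-t_1),\qquad1\leq i<n,\quad 0\leq l\leq s/R,\quad l\in\Z.
\]
There are at least $(n-1)s/R$ of them, and their mutual distances are $\gtrsim s^{1/\alpha}$ by \eqref{apart}. We claim that $v_{i,l}<T/10$ and
\[
d(\vf^uq,\vf^{u+v_{i,l}}q)\leq(l+1)R\leq2s\qquad\text{for $|u|\leq3T$.}
\]
This follows by induction on $l$. At each step one knows that $v_{i,l}<3T/10$. The distance estimate then follows from \eqref{period}, and \eqref{sync} restores the bound $T/10$.

Consequently, for every $|u|\leq3T$, the plaque $\gamma_q$ spends a time $\gtrsim(n-1)s^{1+1/\alpha}/R$ in the ball $B(\vf^uq,3s)$. A maximal $6s$-separated subset of $\vf^{[-3T,3T]}q$ thus has $\lesssim Rs^{-1-1/\alpha}/(n-1)$ points. By the definition of $s$, the balls of radius $9s$ about these points cover the set whose volume is $V(R)$. Hence
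\[
V(R)\lesssim\frac{R\,s^{2-1/\alpha}}{n-1}\lesssim\frac R{n-1}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:main}
One has that $|\xi-\xi'|\lesssim\Phi(x,z)$, where
\[
\Phi(x,z)=\log\frac2\rho\ \sum_{\substack{R\in2^{\Z}\\ \rho/2\leq R\leq\eta_2}}\frac{R^{2-1/\alpha}}{V(R)} .
\]
The functions $\Phi$ associated with the flows in $\K$ are uniformly integrable on $\PP_0$.
\end{lemma}

\begin{proof}
Let $J$ be the largest integer such that $2^J\rho\leq\eta_2$. Cut $\sigma_x$ and $\sigma_{x'}$ at the distances $2\rho,4\rho,\dots,2^J\rho$ from $\gamma_x$. This divides $\kappa$ into $2J+1$ pieces. We assign the scale $\rho$ to the two end pieces, the scale $2^i\rho$ to the pieces between the cuts $2^i\rho$ and $2^{i+1}\rho$, and the scale $2^J\rho$ to the middle piece.

By \eqref{nontan}, a piece of scale $R$ has length $\lesssim R$. It consists of $\lesssim R^{1-1/\alpha}$ many $R$-arcs, and each of them is admissible as $Q$ in Lemma \ref{lem:count}. Let $G$ be the maximum of $R^{1-1/\alpha}k(R)$ over the scales. We claim that
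\begin{equation}\label{pieces}
b(S,S')\lesssim G\qquad\text{for any two pieces $S$ and $S'$.}
\end{equation}

Let $R\leq R'$ be their scales, and set $K=\max\{k(R),k(R')\}$. Cut $S'$ into $R'$-arcs. Cut $S$ into blocks, each of which is an $R'$-arc and consists of at most $K/k(R)$ many $R$-arcs. The total number of arcs of $S'$ and blocks of $S$ can be taken to be
\[
L\lesssim R^{1-1/\alpha}k(R)/K+(R')^{1-1/\alpha}.
\]
There are three kinds of pairs to consider.
\begin{itemize}
\item If $Q$ and $Q'$ are arcs of $S'$, then $b(Q,Q')\lesssim k(R')$, by Lemmas \ref{lem:count} and \ref{lem:cyl}(i).
\item For the same reason, $b\lesssim k(R)$ for any two $R$-arcs of $S$. By Lemma \ref{lem:cyl}(ii), $b(P,P')\lesssim K$ for any two blocks $P$ and $P'$.
\item For a block $P$ and an arc $Q$ of $S'$, Lemma \ref{lem:count} at the scale $R'$ gives $n(P,Q)\lesssim k(R')$. Hence $b(P,Q)\lesssim K$, by the previous two cases and Lemma \ref{lem:cyl}(i).
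\end{itemize}
Lemma \ref{lem:cyl}(ii) now yields $b(S,S')\lesssim KL$. Since $(R')^{1-1/\alpha}\leq R^{1-1/\alpha}$, this proves \eqref{pieces}. By Lemma \ref{lem:cyl}(iii), $|\xi-\xi'|\lesssim JG\lesssim\Phi$.

It remains to prove the uniform integrability. Let $r\leq2\eta_2$. Splitting the following integral at $\rho=r^3$, and using \eqref{V} on dyadic ranges of $\rho$ below $r^3$, we obtain that
\[
\int_{\{\rho\leq r\}}\log\frac2\rho\,d\mu\lesssim V(r)\log\frac2r .
\]
Therefore,
\[
\int_{\{\rho\leq\delta\}}\Phi\,d\mu\lesssim\sum_{R\in2^\Z,\ R\leq\eta_2}R^{2-1/\alpha}\min\Big\{\log\frac2R,\ \frac{\delta}{R^3}\log\frac2\delta\Big\}.
\]
Since $\alpha>\frac12$, the right-hand side tends to $0$ with $\delta$. On the set $\{\rho>\delta\}$, the function $\Phi$ is bounded by a constant depending on $\delta$.
\end{proof}

For plaques that are not close to each other, a cruder bound suffices.

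\begin{lemma}\label{lem:crude}
For every $\eta>0$ there exists a constant $C_\eta$ such that
\[
|w_h(x,z)|\leq C_\eta W_{[x,\vf^hx]}(z)\qquad\text{and}\qquad|D(x,z)|\leq C_\eta W_{\nu_x}(z)
\]
for a.e.\ $(x,z)\in\PP$ with $\dist(x,\gamma_z)\geq\eta$.
\end{lemma}

\begin{proof}
By (P1), the parts of $\gamma_x$ and $\gamma_z$ near $x$ are at a distance bounded below in terms of $\eta$. The segment $\vf^{[0,h]}x$ can thus be deformed, away from $\gamma_z$, into a broken geodesic with at most $C_\eta$ sides that stays at a definite distance from $\gamma_z$. The first inequality follows from Lemma \ref{lem:W}.

As for the second, let $(x,z)\in\PP_0$. By Lemma \ref{lem:avoid}, there is a broken geodesic $\tau_1$ from $o(x)$ to $x$ at distance at least $\delta=\delta(\eta)$ from $\gamma_z$. Let $y$ be a point of $\gamma_z$ nearest to $x$. Take $\delta_2\ll\delta_1\ll\delta$, and cut $[x,y]$, $\tau_1$ and $\sigma_x$ into at most $C_\eta$ pieces of length less than $\delta_2$.

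By erasing loops from $\pi[x,y]$, we obtain a simple arc $e$ from $x$ to $z$. It consists of arcs contained in the projections of some of the pieces, each used once and in the original order. Let $\tau$ follow $\pi\tau_1$ until just before its first point on $e$, and then run to $x$ closely alongside $e$.

The piece of $[x,y]$ whose projection contains that point shares a plaque with a point of $\tau_1$. By (P1), it is at distance at least $\delta_1$ from $\gamma_z$. The same holds for the earlier pieces, since $\dist(\cdot,\gamma_z)$ decreases along $[x,y]$. Thus $\tau$ and $\pi\tau_1$ consist of at most $C_\eta$ paths, each contained in a set $\pi(B(p,\delta_2))$ with $\dist(p,\gamma_z)\geq\delta_1$. By (P3) and Lemma \ref{lem:cyl}(ii), applied with $k=0$ in the cylinder $\Pi_x\setminus\{z\}$,
\[
|\lk(\pi\tau_1\cdot\tau^{-1},z)|\leq C_\eta .
\]

Next, (P3) shows that a loop made of two subpaths of the pieces of $\tau$ and $\pi\sigma_x$ cannot wind about both $x$ and $z$. By \eqref{both}, the lifts to $\HH$ of any two such pieces satisfy $n(P,Q)\leq2$, one unit being allowed for the real endpoints. Lemma \ref{lem:cyl} then gives $|\xi(\tau)-\xi(\pi\sigma_x)|\leq C_\eta$. Finally, $|\lk(\nu_x\tau_1^{-1},z)|\leq C_\eta W_{\nu_x}(z)$ by Lemma \ref{lem:W}. Adding the three estimates completes the proof.
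\end{proof}

\begin{proposition}\label{prop}
The functions $w_h+\partial_hD$, for $\vf\in\K$ and $h\leq h_0$, are uniformly integrable. Moreover, $m\{|D|>n\}\to0$ as $n\to\infty$, uniformly in $\vf\in\K$.
\end{proposition}

\begin{proof}
Where both $(x,z)$ and $F_h(x,z)$ lie in $\PP_0$, use \eqref{identity} and Lemmas \ref{lem:main} and \ref{lem:W}. Elsewhere, (P1) bounds the distances of both $x$ and $\vf^hx$ from $\gamma_z$ from below, and Lemmas \ref{lem:crude} and \ref{lem:W} apply to each of the three terms. The second assertion follows from the same two lemmas, since $m\{\dist(x,\gamma_z)<\eta\}\lesssim\eta^\alpha$ by \eqref{V}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:def}]
Proposition \ref{prop}, with $\K=\{\vf\}$, shows that $\int^*w_h\,dm$ exists. It also shows that the expression $I(h)$ in parentheses in \eqref{def} is bounded for small $h$.

Let $c$ be the geodesic triangle with vertices $x$, $\vf^hx$ and $\vf^{h+h'}x$. Then
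\begin{align*}
w_{h+h'}&=w_h+w_{h'}\circ F_h+\lk(c,z),\\
a(x,\vf^{h+h'}x)&=a(x,\vf^hx)+a(\vf^hx,\vf^{h+h'}x)-\Fl(c).
\end{align*}
The corrector $D$ does not depend on $h$, and $\partial_{h+h'}D=\partial_hD+(\partial_{h'}D)\circ F_h$. Thus $I(h+h')=I(h)+I(h')$. Being bounded, $I$ is linear.

The independence of $a$ follows from Lemma \ref{lem:prim}. Finally, $h$ and $\eta_3$ can be taken arbitrarily small. Formula \eqref{def} then involves only the plaques that pass arbitrarily close to $x$, and these do not depend on the auxiliary constants.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}: case $\alpha>\frac12$}
Assertion (ii) depends on both parts of Proposition \ref{prop}. Assertion (iii) is obtained by absorbing the change of chords into the corrector and the primitive.

\begin{proof}[Proof of Theorem \ref{thm:main}]
(i) Let $\vf$ be smooth. By Stokes' theorem and the area formula, the function $\lk(c,\cdot)$ has integral $\int_cA$ for every small piecewise smooth loop $c$. Its $L^1(\mu)$ norm is bounded by a multiple of the area of a spanning disc. Thus $a(x,y)=\int_{[x,y]}A$ is a primitive, $w_h\in L^1(m)$, and \eqref{def} equals
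\[
\frac1h\int_M\Big(\int_{\vf^{[0,h]}x}A\Big)dx=\int_MA(X)\vol=\int_MA\wedge dA .
\]

(ii) Take $\K=\{\vf\}\cup\{\vf_k\}$ and fix a small $h$. We drop the index $h$, mark by an index $k$ the objects associated with $\vf_k$, and set $w^*=w+\partial D$. By Lemma \ref{lem:prim}, it suffices to show that $\int w_k^*\,dm_k\to\int w^*\,dm$.

We first transfer these functions to one space. Represent $(x,z)\in\PP$ by the points $(x,\vf^tz)\in M\times M$ with $0<t<T$. Let $F$ act without changing $t$, and extend all functions by $0$. Do the same for each $\vf_k$. All integrals are then taken over $M\times M$ with respect to $T^{-1}dx\,dy$. By the continuity of $\theta$ and the homotopy invariance of intersection numbers, $w_k\to w$ a.e.

Let $\ve>0$. By Lusin's theorem, there is a continuous function $\widetilde D$ that agrees with $D$ off a set of measure $\ve$, and has compact support in the open set representing $\PP_0$. Then $\partial_k\widetilde D\to\partial\widetilde D$ pointwise. Hence, for large $k$, the set
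\[
Z_k=\{|w_k+\partial_k\widetilde D-w^*|>\ve\}
\]
has measure at most $3\ve$. Set $E_k=D_k-\widetilde D$. Off $Z_k$,
\[
|\partial_kE_k-(w_k^*-w^*)|\leq\ve .
\]
Let $Z_{k,n}$ be the set where $|E_k|>n$ or $|E_k\circ F_k|>n$. By Proposition \ref{prop}, its measure does not exceed $2\ve+\lambda_n$, where $\lambda_n\to0$ and $\lambda_n$ is independent of $k$ and $\ve$. Off $Z_{k,n}$ we have that $\partial_kE_k^{(n)}=\partial_kE_k$. Thus \eqref{trunc} yields
\[
\Big|\int(w_k^*-w^*)\Big|\leq C\ve+6n\ve+2\int_{Z_k\cup Z_{k,n}}\big(|w_k^*|+|w^*|\big).
\]
Let $k\to\infty$, then $\ve\to0$, and then $n\to\infty$. The last term tends to $0$ by uniform integrability.

(iii) The map $f$ preserves plaques, the measures $\mu$, and intersection numbers. Hence $\Hel(\psi)$ is given by formula \eqref{def} for the flow $\vf$, with the chords $[x,y]$ replaced throughout by
\[
[x,y]'=f^{-1}[f(x),f(y)].
\]
We mark the corresponding objects by a prime. Choose $\eta_3$ so small that functions supported in $\PP_0$ are correctors for both formulas, and let $\delta\ll\eta_3$. For $d(x,y)<\delta$, set
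\[
u(x,y;z)=\lk\big([x,y][y,x]',z\big).
\]
The sum of $u$ over the sides of a small triangle equals $\lk(c,z)-\lk(c',z)$, where $c$ and $c'$ are the unprimed and the primed triangle. It is bounded in $L^1(\mu)$, by Lemma \ref{lem:W} applied to $\vf$ and to $\psi$.

Given a geodesic segment in $B(x,20\eta_0)$, divide it into the least number of equal parts of length less than $\delta$. Call the sum of $u$ over these parts the \emph{$u$-sum} of the segment. A subdivided geodesic polygon with at most five sides bounds a chain of at most $C_\delta$ triangles of diameter less than $\delta$. Its $u$-sum is therefore bounded in $L^1(\mu)$.

Let $U(x,z)$ be the $u$-sum of $\nu_x$ if $(x,z)\in\PP_0$, and $0$ otherwise. We claim that
\[
u^*(x,y;z)=u(x,y;z)+U(x,z)-U(y,z)
\]
is bounded in $L^1(\mu)$, uniformly for $d(x,y)<\delta$.

Suppose first that $(x,z)$ and $(y,z)$ lie in $\PP_0$. Join $o(x)$ to $o(y)$ by a broken geodesic $\beta$ at distance at least $\eta_2$ from $\gamma_x$. Its $u$-sum vanishes at $z$, because each term comes from a small loop far from $\gamma_z$. Thus $u^*$ is the $u$-sum of the polygon $\nu_x[x,y]\nu_y^{-1}\beta^{-1}$, which does not depend on $z$.

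Otherwise, both $x$ and $y$ are at distance at least $\eta_3/2$ from $\gamma_z$, and $u(x,y;z)=0$. If $(x,z)\in\PP_0$, then Lemma \ref{lem:avoid} provides a broken geodesic from $o(x)$ to $x$ whose $u$-sum vanishes at $z$. Hence $U(x,z)$ is the $u$-sum of one of a bounded number of triangles that do not depend on $z$. The same applies to $U(y,z)$. The claim follows.

As a consequence,
\[
a'(x,y)=a(x,y)-\int u^*(x,y;z)\,d\mu(z)
\]
is a primitive for the primed chords. On the other hand, $w_h'=w_h+u(x,\vf^hx;z)$, whence
\[
w_h'+\partial_h(D-U)=w_h+\partial_hD+u^*(x,\vf^hx;z).
\]
The two contributions of $u^*$ cancel in \eqref{def}, and $\Hel(\psi)=\Hel(\vf)$.

The same argument, with $f$ the identity and $[x,y]'$ the geodesics of another metric, shows that $\Hel$ is independent of the metric.
\end{proof}

\subsection{Proof of Theorem \ref{thm:sharp}: case $\alpha<\frac12$}
Helicity can be changed by twisting thin tubes of orbits, as in \cite{GG}. In order to reach the exponent $\frac12$, we first fold the tubes at many scales. This increases their flux in relation to their width.

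\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Normalize the period of $\vf$ to be $1$. Near an orbit there are coordinates $(x,y,t)\in(-2,2)^2\times\R/\Z$ in which $\vf$ is generated by $\partial_t$, and $\vol$ is a constant multiple of $dx\wedge dy\wedge dt$.

\smallskip\noindent
\emph{Part 1: One fold.}
Let $K$ be a large integer. In the annulus $(-1,1)\times\R/\Z$, with coordinates $(x,t)$, take the $2K$ segments $\{|x|\leq\frac12,\ t=i/(2K)\}$. Join them by congruent smooth turns, alternately on the right and on the left. The resulting closed curve is isotopic to $\{x=0\}$ and bisects the area. Its length $L$ is comparable to $K$. It has a tubular neighborhood of width comparable to $1/K$, with area-preserving coordinates whose distortion is bounded independently of $K$. The second of these coordinates is arclength along the curve.

For a small absolute constant $\ve$, map the point $(x,t)$ with $|x|\leq2\ve$ to the point with tubular coordinates $(x/L,Lt)$. This embedding preserves area, and the two complementary annuli have the same areas as those of the strip. By the isotopy extension theorem and Moser's theorem \cite{Mo}, there is a compactly supported area-preserving isotopy $(g_\lambda)_{\lambda\in[0,1]}$ of the annulus such that $g_0$ is the identity and $g_1$ agrees with the embedding for $|x|\leq\ve$.

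Lift this isotopy to $\R^2$, and set $\Lambda(x,t)=(\ve x,t/K^2)$. The map $f=g_1\Lambda$ sends the strip $\{|x|\leq1\}$ into itself, and there
\begin{equation}\label{fold}
|Df|\leq C_0/K,\qquad|(Df)^{-1}|\leq C_0K,
\end{equation}
where $C_0\geq1$ is independent of $K$. Below, $C_K$ denotes constants that depend on $K$ only.

\smallskip\noindent
\emph{Part 2: Iteration.}
Let $m$ be a positive integer. For $j\geq0$, set $\Lambda_j=m^{-1}\Lambda^j$ and
\[
Q_j=\{|x|\leq\ve^j/m,\ |y|\leq1+2^{-j-1}\}.
\]
Let $\chi_j(y)$ be a cut-off function that equals $1$ for $|y|\leq1+2^{-j-2}$, vanishes for $|y|\geq1+2^{-j-1}$, and satisfies $|\chi_j'|\leq C2^j$. Let $G_j$ keep $y$ fixed and act on $(x,t)$ as $\Lambda_j\,g_{\chi_j(y)}\Lambda_j^{-1}$. This is a volume-preserving diffeomorphism of $S^3$ supported in $Q_j$. Set
\[
h_n=G_0\cdots G_{n-1},\qquad\psi_n^s=h_n\vf^sh_n^{-1},
\]
so that $\psi_0=\vf$. Consider the translation-invariant norms
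\[
|\cdot|_j=(K\ve)^{-j}|dx|+|dy|+K^j|dt| .
\]

On $Q_n$, the map $h_n$ acts on $(x,t)$ as $m^{-1}f^n\Lambda_n^{-1}$. By \eqref{fold}, the pull-back of the metric under $h_n$ is comparable to $|\cdot|_n$ there, within a factor $C_KC_0^n$. With respect to $|\cdot|_j$, the maps $G_j^{\pm1}$ are $C_K$-Lipschitz and move points by at most $C_KK^{-j}/m$. On $Q_j\setminus Q_{j+1}$, with $j<n$, one has that $h_n=h_jG_j$. The pull-back metric is thus comparable to $|\cdot|_j$ on this set, within a factor $C_KC_0^j$.

The sets $Q_j$ and the norms $|\cdot|_j$ are invariant under $\vf$. Hence, on $[-1,1]\times S^3$,
\begin{equation}\label{est1}
\operatorname{Lip}(\psi_n)\leq C_KC_0^{2n}K^n,\qquad\|\psi_{n+1}-\psi_n\|_\infty\leq C_KC_0^nK^{-n}/m .
\end{equation}

\smallskip\noindent
\emph{Part 3: Twisting.}
In the coordinates $(m\ve^{-n}x,\,mK^ny)$, the cross-section of $Q_n$ contains a row of $mK^n$ disjoint unit discs. Fix a nonzero, nonnegative function $\omega\in C_0^\infty(0,1)$. Given $N\in\R$, let $\Theta^s$ keep $t$ fixed and rotate the circle of radius $r$ in each of these discs by the angle $sN\omega(r)$. This flow preserves volume and commutes with $\vf$. Therefore
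\[
\psi^s=h_n\vf^s\Theta^sh_n^{-1}
\]
is a smooth flow without rest points. The argument of Part 2 gives
\begin{equation}\label{est2}
\operatorname{Lip}(\psi)\leq C_KC_0^{2n}(K^n+|N|),\qquad\|\psi-\psi_n\|_\infty\leq C_KC_0^nK^{-n}/m .
\end{equation}

Let $A$ be a $1$-form for $\vf$ as in \eqref{hel}. The corresponding form for $\vf^s\Theta^s$ is $A+H\,dt$, where $H(x,y)$ is the compactly supported Hamiltonian of $\Theta$. Conjugation by $h_n$ preserves \eqref{hel}, and hence
\[
\Hel(\psi)-\Hel(\vf)=2\int H\,dt\wedge dA .
\]
Each disc has area proportional to $\ve^nK^{-n}m^{-2}$, and contributes a fixed multiple of $N$ times the square of its area. Thus
\begin{equation}\label{change}
\Hel(\psi)-\Hel(\vf)=c_0N\ve^{2n}K^{-n}m^{-3}
\end{equation}
for some constant $c_0\neq0$.

Since $\alpha<\frac12$, there exists $\gamma>0$ such that $\alpha(2+\gamma)<1$. Fix $K$ so large that
\[
C_0^2K^{\alpha(2+\gamma)-1}\leq\tfrac12\qquad\text{and}\qquad\ve^2K^\gamma\geq2 .
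\]
Assume that $|N|\leq K^{(1+\gamma)n}$. The H\"older seminorm of a map $v$ is at most $2\|v\|_\infty^{1-\alpha}\operatorname{Lip}(v)^\alpha$. Applying this to $\psi-\psi_n$ and to each $\psi_{j+1}-\psi_j$, we deduce from \eqref{est1} and \eqref{est2} that
\[
\|\psi-\vf\|_{C^\alpha}\leq C_Km^{\alpha-1}\sum_{j=0}^n2^{-j}\leq 2C_Km^{\alpha-1}.
\]
Choose $m$ so that the last expression is less than $\delta$. By \eqref{change}, the admissible values of $N$ produce every change of helicity whose absolute value is at most $|c_0|2^nm^{-3}$. For large $n$, this range includes $c-\Hel(\vf)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ar} V.~I. Arnold, \textit{The asymptotic Hopf invariant and its applications}, Selecta Math. Soviet. \textbf{5} (1986), 327--345.

\bibitem{AK} V.~I. Arnold and B.~A. Khesin, \textit{Topological methods in hydrodynamics}, second edition, Springer, 2021.

\bibitem{CO} W.~C. Chewning and R.~S. Owen, \textit{Local sections of flows on manifolds}, Proc. Amer. Math. Soc. \textbf{49} (1975), 71--77.

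\bibitem{CHMSS} D.~Cristofaro-Gardiner, V.~Humili\`ere, C.~Y. Mak, S.~Seyfaddini and I.~Smith, \textit{Subleading asymptotics of link spectral invariants and homeomorphism groups of surfaces}, arXiv:2206.10749.

\bibitem{ES} O.~Edtmair and S.~Seyfaddini, \textit{A universal extension of helicity to topological flows}, arXiv:2508.10609.

\bibitem{GG} J.-M. Gambaudo and \'E.~Ghys, \textit{Enlacements asymptotiques}, Topology \textbf{36} (1997), 1355--1379.

\bibitem{Gh} \'E.~Ghys, \textit{Knots and dynamics}, International Congress of Mathematicians (Madrid, 2006), Vol.~I, Eur. Math. Soc., 2007, 247--277.

\bibitem{GKN} V.~Giri, H.~Kwon and M.~Novack, \textit{Non-conservation of a generalized helicity in the Euler equations}, arXiv:2601.05869.

\bibitem{Ho} H.~Hopf, \textit{\"Uber die Sehnen ebener Kontinuen und die Schleifen geschlossener Wege}, Comment. Math. Helv. \textbf{9} (1937), 303--319.

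\bibitem{MM} H.~A. Masur and Y.~N. Minsky, \textit{Geometry of the complex of curves II: Hierarchical structure}, Geom. Funct. Anal. \textbf{10} (2000), 902--974.

\bibitem{Mo} J.~Moser, \textit{On the volume elements on a manifold}, Trans. Amer. Math. Soc. \textbf{120} (1965), 286--294.

\bibitem{MS} S.~M\"uller and P.~Spaeth, \textit{Helicity of vector fields preserving a regular contact form and topologically conjugate smooth dynamical systems}, Ergodic Theory Dynam. Systems \textbf{33} (2013), 1550--1583.

\bibitem{Sc} S.~Schwartzman, \textit{Asymptotic cycles}, Ann. of Math. \textbf{66} (1957), 270--284.

\bibitem{Vo} T.~Vogel, \textit{On the asymptotic linking number}, Proc. Amer. Math. Soc. \textbf{131} (2003), 2289--2297.

\bibitem{Wh} H.~Whitney, \textit{Cross-sections of curves in $3$-space}, Duke Math. J. \textbf{4} (1938), 222--226.

\end{thebibliography}

\end{document}
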